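\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[square,authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{The Singularity of Gaussian Measures under the Euler Flow of an Ideal Fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that the Euler flow of an ideal fluid on a closed Riemannian manifold of dimension $n\ge2$ has no quasi-invariant Gaussian measure of full support in the Sobolev class $H^s$, $s>n/2+1$. Whatever its mean and covariance, such a measure becomes singular at every time $t\neq0$ with respect to itself and to every other Gaussian measure of full support. On the two-torus we also treat degenerate homogeneous measures, and the standard power-law measures in the whole range where the vorticity is bounded. The proof attaches an entropy to a Gaussian measure and shows that nonsingular maps must respect it. The resulting identity is Lipschitz in Lagrangian variables, where it can be differentiated.
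\end{abstract}

\tableofcontents

\section{Introduction}

Statistical theories of fluid motion begin by drawing the initial velocity at random, usually from a Gaussian law. One then wants to compare the ensemble at a later time with the one that was prepared. Galerkin truncations of the Euler equations preserve phase volume (\cite{Lee1952}), so for them the evolved law has a density with respect to any nondegenerate initial Gaussian.

In infinite dimensions there is no phase volume. What may survive of Liouville's theorem is \emph{quasi-invariance}: the flow may preserve the null sets of a Gaussian measure. Starting with \cite{Tzvetkov2015}, this has been proved for many dispersive Hamiltonian equations. Without dispersion it can fail (\cite{OST2018}), although for the cubic Szeg\H{o} equation it holds above a threshold of regularity (\cite{CoTo2024}).
\medskip

Our aim is to decide the question for an ideal fluid. In two dimensions, white noise vorticity is invariant in a weak sense (\cite{AlCr1990}), but its samples are far from classical solutions. For regular fields on the two-torus with independent Fourier coefficients, \cite{BeLa2023} showed that a generic Gaussian measure is not invariant. The classification of the invariant ones is the subject of \cite{Liu2026}. Non-invariance, however, does not exclude a density. Closer to our question, \cite{SuLa2026} found obstructions to quasi-invariance for transport flows on Riemannian manifolds, and \cite{NiTo2026} showed that the Navier--Stokes flow and the heat flow produce mutually singular laws from Gaussian data. To our knowledge it has remained open whether the Euler flow admits a nondegenerate quasi-invariant Gaussian measure on classical solutions.

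\emph{We prove that it does not, in any dimension and for any covariance: the image of a Gaussian measure of full support in $H^s$ under the time $t$ map, $t\ne0$, is singular with respect to every Gaussian measure that is centered or has full support.} It follows that every invariant probability measure on $H^s$ is singular with respect to every Gaussian measure of full support. On the two-torus we obtain a dichotomy for homogeneous Gaussian vorticities: either almost every sample is a steady flow, or the laws at distinct times are mutually singular.

The method comes from \cite{VaMa2005}. In showing that the Euler flow is Poisson, they faced a time $t$ map that is not differentiable on $H^s$. They did their calculus in Lagrangian representation, which is smooth by \cite{EbMa1970}, and then reduced. We treat a measure-theoretic structure in the same way. Absolute continuity yields an identity that can be written in terms of the particle positions. It can therefore be differentiated with respect to the initial velocity, even in directions along which the Gaussian measure cannot be shifted, and the derivative reduces to a linear condition on the Eulerian velocity.
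\medskip

The paper is arranged as follows. In \S\ref{s:background} we collect what is needed about the Euler flow and Gaussian measures, and \S\ref{s:motivation} explains the difficulties. In \S\ref{s:entropy} we prove a comparison theorem for Gaussian measures on an abstract Hilbert space. It is applied to fluids in \S\ref{s:euler}, where the main results are Theorems \ref{t:main}, \ref{t:torus} and \ref{t:rough}. Some remaining questions are listed in \S\ref{s:conclusions}.

\section{The Euler Flow and Its Short Waves}\label{s:background}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$. We identify vectors with covectors. Let $\X^s$ be the space of divergence free vector fields of class $H^s$, and $\mathcal D^s$ the group of volume preserving $H^s$ diffeomorphisms. Throughout, $s>n/2+1$, so that $H^s\subset C^{1,\alpha}$ for some $\alpha>0$. The Euler equations are
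\[
\partial_\tau u_\tau+\nabla_{u_\tau}u_\tau=-\operatorname{grad}p_\tau,\qquad \operatorname{div}u_\tau=0,\qquad u_0=u .
\]
Let $\mathcal O_t$ be the set of $u\in\X^s$ whose solution exists in $\X^s$ from time $0$ to time $t$. For such $u$ write $\Phi_t(u)=u_t$, and let $\eta_t(u)$ be the particle position map.

\begin{proposition}[\cite{EbMa1970}]\label{p:EM}
The set $\{(t,u):u\in\mathcal O_t\}$ is an open neighborhood of $\{0\}\times\X^s$. On this set, $\Phi$ is continuous with values in $\X^s$, and $\eta$ is $C^\infty$ with values in $\mathcal D^s$.
\end{proposition}

Thus $\Phi_t$ is a homeomorphism of $\mathcal O_t$ onto $\mathcal O_{-t}$. For $n=2$ solutions are global, as goes back to \cite{Wolibner1933}. The vorticity two-form $\Omega_\tau=du_\tau$ satisfies $\eta_\tau^*\Omega_\tau=\Omega_0$, and for $a>0$
\begin{equation}\label{e:scaling}
\Phi_t(au)=a\,\Phi_{at}(u),\qquad \eta_t(au)=\eta_{at}(u).
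\end{equation}
We also use the usual energy estimate: on compact subsets of $\mathcal O_t$, the maps $\Phi_\tau$ with $\tau$ between $0$ and $t$ are uniformly Lipschitz for the $L^2$ norm.

\paragraph{Short Waves.}
Let $Gb=\nabla_bu_\tau$. A short wave with position $x$, wave vector $\xi$ and amplitude $b\perp\xi$ evolves by
\begin{equation}\label{e:bas}
\dot x=u_\tau(x),\qquad \frac{D\xi}{d\tau}=-G^T\xi,\qquad \frac{Db}{d\tau}=-Gb+2\frac{\scal{Gb}{\xi}}{|\xi|^2}\,\xi ;
\end{equation}
see \cite{FrVi1991} and \cite{LiHa1991}. By a \emph{symbol} we mean a continuous family $X(x,\xi)$ of symmetric endomorphisms of $\xi^\perp$ that depends only on $x$ and the line spanned by $\xi$. Symbols form a separable Banach space under the uniform norm. A \emph{weight} is a positive definite symbol. For a weight $Q$ and $u\in\mathcal O_t$, define the weight $Q^{u,t}$ by
\begin{equation}\label{e:pullback}
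|\xi_0|^2\scal{Q^{u,t}(x_0,\xi_0)b_0}{b_0}=|\xi_t|^2\scal{Q(x_t,\xi_t)b_t}{b_t}
\end{equation}
for all solutions of (\ref{e:bas}). It is immediate that
\begin{equation}\label{e:cocycle}
Q^{au,t}=Q^{u,at},\qquad Q^{u,t+\tau}=(Q^{v,\tau})^{u,t}\quad\text{for } v=\Phi_t(u).
\end{equation}
If $Q$ is smooth, then $Q^{v,\tau}=Q+\tau\Lg_vQ+o(\tau)$ uniformly, where the symbol $\Lg_vQ$ is linear in the $1$-jet of $v$. Using a smooth, time independent, divergence free field $v$ in (\ref{e:bas}) and (\ref{e:pullback}), we obtain a one-parameter group $e^{\tau\Lg_v}$ acting on smooth weights.

For any divergence free field, the logarithmic derivative of the Gram determinant of $n-1$ independent amplitudes is $2\scal{G\xi}{\xi}/|\xi|^2$. This is minus the logarithmic derivative of $|\xi|^2$. Hence, for the identity weight $I$,
\begin{equation}\label{e:det}
\det I^{u,t}=\bigl(|\xi_t|/|\xi_0|\bigr)^{2(n-2)},
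\end{equation}
and likewise for $e^{t\Lg_v}I$. In particular, when $n=2$ a weight is a positive function on the projectivized cotangent bundle, and $Q^{u,t}(x_0,\xi_0)=Q(x_t,\xi_t)$.

\begin{lemma}\label{l:lip}
The map $u\mapsto Q^{u,t}$ is continuous on $\mathcal O_t$. It is locally Lipschitz if $Q$ is smooth.
\end{lemma}

\begin{proof}
Pass to Lagrangian variables. We have $x_\tau=\eta_\tau(x_0)$ and $\eta_\tau^*\xi_\tau=\xi_0$. Write $b_\tau=T\eta_\tau\,\tilde b_\tau$ with $\tilde b_\tau\in\xi_0^\perp$. Pairing the last equation of (\ref{e:bas}) with $T\eta_\tau Y$ gives
\begin{equation}\label{e:lagr}
\frac{d}{d\tau}\Bigl[(\eta_\tau^*g)(\tilde b_\tau,Y)\Bigr]=-\Omega_0(\tilde b_\tau,Y)\qquad\text{for all }Y\in\xi_0^\perp .
\end{equation}
This is a linear ODE for the covector $(\eta_\tau^*g)(\tilde b_\tau,\cdot)$ on the fixed space $\xi_0^\perp$. Its coefficients are smooth functions of $\Omega_0(x_0)$ and of the $1$-jet of $\eta_\tau$ at $x_0$. By Proposition \ref{p:EM} these are locally Lipschitz in $u$, uniformly in $x_0$ and $\tau$. Both claims follow from Gronwall's inequality and (\ref{e:pullback}).
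\end{proof}

\paragraph{Operators of Order Zero.}
Let $\mathfrak A$ be the norm closure of the classical pseudodifferential operators of order zero acting on square integrable two-forms.

\begin{proposition}[see \cite{Seeley1959,Seeley1965}]\label{p:psido}
The algebra $\mathfrak A$ contains the compact operators and the continuous bundle endomorphisms. The principal symbol identifies $\mathfrak A$, modulo compact operators, with the $C^*$-algebra of continuous endomorphisms of $\Lambda^2T^*M$ over the cosphere bundle. Conjugation by the pullback $\eta^*$ of a $C^{1,\alpha}$ diffeomorphism preserves $\mathfrak A$ and acts on principal symbols by pullback.
\end{proposition}

The regularity $C^{1,\alpha}$ suffices for the last statement because, for a singular kernel $K$ of degree $-n$, the difference $K(\eta(x)-\eta(y))-K(D\eta(x)(x-y))$ is $O(|x-y|^{\alpha-n})$ and so defines a compact operator.

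Let $\Hs=\X^1$, with the equivalent norm $\|w\|^2=\|dw\|_{L^2}^2+\|w\|_{L^2}^2$. Given a symbol $X$, transfer it to two-forms by the isometry $b\mapsto\xi\wedge b$, $|\xi|=1$, and extend it by zero on the orthogonal complement. Choose a real self-adjoint $A_X\in\mathfrak A$ with this principal symbol, and define $\Op X$ on $\Hs$ by the quadratic form $\scal{A_X\,dw}{dw}_{L^2}$.

The projection onto exact forms has as its principal symbol the projection onto $\xi\wedge\xi^\perp$. Therefore, modulo compact operators, $\Op$ is linear, positive and norm nonincreasing, it satisfies $\Op I=I$, and it commutes with the continuous functional calculus. For a weight $Q$ we correct $\Op Q$ by a compact operator so that its spectrum lies between the extreme eigenvalues of $Q$. We write $\|w\|_Q^2=\scal{(\Op Q)w}{w}$.

\paragraph{Gaussian Measures.}
We refer to \cite{Bogachev1998}. The support of a Gaussian measure on a separable Banach space is its mean plus the closure of its Cameron--Martin space. A closed linear subspace of positive measure contains the support. Call a Gaussian measure \emph{admissible} if its support is a linear subspace. Centered measures and measures of full support are admissible.

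\begin{lemma}\label{l:level}
Let $\mu$ be an admissible Gaussian measure on a separable Banach space. Let $f$ be locally Lipschitz on an open set and constant on a Borel subset $A$ of it. Then for $\mu$-almost every $u\in A$, the function $a\mapsto f(au)$ has derivative zero at $a=1$.
\end{lemma}

\begin{proof}
Let $h\neq0$ be a Cameron--Martin vector. The conditional measures of $\mu$ on lines parallel to $h$ are absolutely continuous. A Lipschitz function of one variable has derivative zero almost everywhere on a level set. Hence $\partial_hf=0$ almost everywhere on $A$. Apply this to countably many $h$ that are dense in $\supp\mu$. As $f$ is locally Lipschitz, for almost every $u\in A$ we get $\partial_hf(u)=0$ for all $h\in\supp\mu$. Take $h=u$.
\end{proof}

For a measure $\mu$ on $\X^s$, let $\mu_t$ be the image under $\Phi_t$ of the restriction of $\mu$ to $\mathcal O_t$.

\section{Motivation: Transport by a Fixed Diffeomorphism}\label{s:motivation}

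This section is informal and is not used in the proofs. Take a Gaussian function with covariance $(1-\Delta)^{-\sigma}$ and compose it with a fixed volume preserving diffeomorphism. The result is again Gaussian, and the principal symbol of its covariance is computed with the transported metric. By the Feldman--H\'ajek theorem, one expects the two laws to be singular unless the diffeomorphism is an isometry. Since vorticity is transported, the same should happen for a fluid. Two things stand in the way.

First, the diffeomorphism depends on the sample. Nonlinear results such as that of \cite{Ramer1974} give sufficient conditions for absolute continuity, but these are not necessary. For example, add a Gaussian constant velocity to an independent homogeneous Gaussian shear flow on the two-torus. The resulting measure is invariant, although the derivative of the flow need not preserve the Cameron--Martin space.

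Second, a general covariance has no symbol. Its eigenvectors may be unrelated to the geometry and its samples may be analytic, so a single sample need not have any roughness that could be followed along the flow.

We deal with both points by looking at the difference of two strongly correlated samples. This difference is spread over many modes however smooth the samples are, so it evolves by (\ref{e:bas}). The entropy needed to keep the two samples close will play the role of the missing symbol.

\section{Entropy of Gaussian Measures on Hilbert Spaces}\label{s:entropy}

In this section $\Hs$ is any separable real Hilbert space. A \emph{metric} is a bounded, symmetric, positive, invertible operator $Q$, and $\|x\|_Q^2=\scal{Qx}{x}$. For $z>0$ define $r\in(0,1)$, $c$ and $h$ by
\[
\frac{r}{1-r^2}=z,\qquad c(z)=\frac r{1+r},\qquad h(z)=c(z)-\frac12\log(1-r^2).
\]
Then $zh'(z)=c(z)$. The function $c$ increases from $0$ to $1/2$, while $c(z)/z=1-r$ decreases.

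Let $\mu$ be a Gaussian measure with covariance $C_\mu$, and let $\lambda_1(Q)\ge\lambda_2(Q)\ge\cdots$ be the nonzero eigenvalues of $C_\mu^{1/2}QC_\mu^{1/2}$. They are summable. For $\theta>0$ set
\[
\En_\mu(Q)=\sum_jh\bigl(\lambda_j(Q)/\theta\bigr),\qquad N_\mu=\sum_jc\bigl(\lambda_j(I)/\theta\bigr).
\]
The parameter $\theta$ is suppressed from the notation, and all limits are taken as $\theta\to0$. Note that $\theta N_\mu\le\sum_j\min(\theta,\lambda_j(I))\to0$, and that $N_\mu\to\infty$ if $C_\mu$ has infinite rank. Below, $N$ is any function of $\theta$ with $N\ge N_\mu$ and $N\to\infty$. Constants $C$ depend only on upper and lower bounds for the metrics involved. The min-max principle and the two monotonicity properties of $c$ give $\sum_jc(\lambda_j(Q)/\theta)\le CN$.

\paragraph{A Coupling.}
Fix $Q$. Abbreviate $\lambda_j=\lambda_j(Q)$, and let $r_j,c_j$ be the values of $r,c$ at $\lambda_j/\theta$. A sample of $\mu$ can be written
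\[
x=\Ex x+\sum_j\sqrt{\lambda_j}\,g_je_j,
\]
with $e_j$ orthonormal for $\|\cdot\|_Q$ and $g_j$ independent standard Gaussians. Obtain $x_\theta$ from $x$ by replacing $g_j$ with $r_jg_j+(1-r_j^2)^{1/2}g_j'$, where $(g'_j)$ is an independent copy of $(g_j)$. Let $\pi_{\mu,Q}$ be the law of $(x,x_\theta)$, and put $\delta=x_\theta-x$. Both marginals of $\pi_{\mu,Q}$ are $\mu$.

This coupling is the entropic optimal transport plan from $\mu$ to itself (compare \cite{JMPC2020}), and $\En_\mu$ is a relative of the $\varepsilon$-entropy of \cite{Kolmogorov1956}. We need only the following explicit facts.

\begin{lemma}\label{l:coupling}
\textup{(a)} The measure $\pi_{\mu,Q}$ is equivalent to $\mu\otimes\mu$, and
\[
\log\frac{d\pi_{\mu,Q}}{d(\mu\otimes\mu)}(x,x')=\En_\mu(Q)-\frac{\|x'-x\|_Q^2}{2\theta}+\varphi_{\mu,Q}(x)+\varphi_{\mu,Q}(x'),
\]
where $\varphi_{\mu,Q}$ has mean zero and variance at most $CN$ under $\mu$.

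\textup{(b)} The vector $\delta$ is a centered Gaussian, with independent components of variance $2\theta c_j\le\min(\theta,2\lambda_j)$ along the $e_j$. Moreover $\Ex\|\delta\|^2\le C\theta N$, $\Pb(\|\delta\|^2>C\theta N)\to0$, and $\Ex\|K\delta\|^2=o(\theta N)$ for every compact operator $K$.

\textup{(c)} For every Borel set $A$, $\Pb(x\in A,\ x_\theta\notin A)\to0$.
\end{lemma}

\begin{proof}
(a) Relative to an independent pair, a standard Gaussian pair $(y,y')$ with correlation $r$ has logarithmic density
\[
-\frac12\log(1-r^2)-\frac{r}{2(1-r^2)}(y-y')^2+\frac{r}{2(1+r)}(y^2+y'^2).
\]
Since $\sum r_j\le\sum\lambda_j/\theta<\infty$, Kakutani's theorem allows us to sum over $j$. This gives the formula with $\varphi_{\mu,Q}=\frac12\sum c_j(g_j^2-1)$, whose variance is $\frac12\sum c_j^2$.

(b) The variances are $2\lambda_j(1-r_j)=2\theta c_j$. Hence $\|\delta\|_Q^2$ has mean at most $C\theta N$ and variance at most $C\theta^2N$, which gives the first two bounds. If $K$ has finite rank, then $\Ex\|K\delta\|^2=O(\theta)$. A compact $K$ is a norm limit of such operators.

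(c) Approximate $1_A$ in $L^2(\mu)$ by bounded continuous functions of finitely many $g_j$, and use that $r_j\to1$ for each $j$.
\end{proof}

\paragraph{Dependence on the Metric.}
Let $\Gamma_\mu=c(C_\mu/\theta)$, with $c(0)=0$. Then $0\le\Gamma_\mu\le\frac12$ and $\tr\Gamma_\mu=N_\mu$, so $\tr(\Gamma_\mu K)=o(N)$ for compact $K$.

\begin{proposition}\label{p:sandwich}
The function $\En_\mu$ is concave. For metrics $Q$ and $R$,
\begin{equation}\label{e:ess}
\limsup_{\theta\to0}\,N^{-1}|\En_\mu(R)-\En_\mu(Q)|\le C\|R-Q\|_{\rm ess},
\end{equation}
where $\|\cdot\|_{\rm ess}$ is the distance to the compact operators. Furthermore,
\begin{equation}\label{e:sandwich0}
\tr(\Gamma_\mu\log Q)\le\En_\mu(Q)-\En_\mu(I)\le\tr\bigl(\Gamma_\mu(Q-I)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
The relative entropy of $\pi_{\mu,Q}$ with respect to $\pi_{\mu,R}$ is nonnegative. By Lemma \ref{l:coupling}(a) this says
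\[
\En_\mu(R)-\En_\mu(Q)\le\frac1{2\theta}\,\Ex\scal{(R-Q)\delta}{\delta},
\]
with $\delta$ taken from the coupling for $Q$. Thus $\En_\mu$ has a supergradient at each point and is concave. Lemma \ref{l:coupling}(b), applied also with $Q$ and $R$ exchanged, gives (\ref{e:ess}). The supergradient at $I$ is $\Gamma_\mu$, which gives the upper bound in (\ref{e:sandwich0}).

For the lower bound, let $e_j$ and $c_j$ refer to the metric $I$. The function $y\mapsto h(e^y)$ is convex with derivative $c(e^y)$, so
\[
\En_\mu(Q)-\En_\mu(I)\ge\sum_jc_j\log\frac{\lambda_j(Q)}{\lambda_j(I)}.
\]
Let $Q_k$ be the compression of $Q$ to the span of $e_1,\dots,e_k$. Compressing $C_\mu^{1/2}QC_\mu^{1/2}$ to this span can only lower its first $k$ eigenvalues. Therefore
\[
\sum_{j\le k}\log\frac{\lambda_j(Q)}{\lambda_j(I)}\ge\log\det Q_k\ge\sum_{j\le k}\scal{(\log Q)e_j}{e_j}.
\]
The last step is Jensen's inequality $\log\scal{Qf}{f}\ge\scal{(\log Q)f}{f}$, summed over an orthonormal eigenbasis of $Q_k$. The $c_j$ are nonincreasing and summable, and the other factors are bounded by $\|\log Q\|$. Summation by parts completes the proof.
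\end{proof}

\paragraph{The Comparison Theorem.}
A nonsingular map that does not expand the differences $\delta$ cannot increase the entropy.

\begin{theorem}\label{t:compare}
Let $\mu,\nu$ be Gaussian measures on $\Hs$ with $N=N_\mu+N_\nu\to\infty$. Let $F:A\to B$ be a Borel isomorphism between Borel sets, such that $\mu(A)>0$ and $F_*(\mu|_A)$ is equivalent to $\nu|_B$. Let $Q,R$ be metrics, and suppose that for every $\varepsilon>0$
\begin{equation}\label{e:hyp}
\pi_{\mu,R}\bigl\{(x,x')\in A\times A:\ \|F(x')-F(x)\|_Q^2>\|x'-x\|_R^2+\varepsilon\theta N\bigr\}\to0 .
\end{equation}
Then $\En_\nu(Q)\le\En_\mu(R)+o(N)$.
\end{theorem}

\begin{proof}
Let $P$ be the restriction of $\pi_{\mu,R}$ to $A\times A$. Its mass tends to $\mu(A)$ by Lemma \ref{l:coupling}(c). Let $P'$ be the pullback under $F\times F$ of the restriction of $\pi_{\nu,Q}$ to $B\times B$. Let $p$ be the density of $\mu|_A$ with respect to the pullback of $\nu|_B$. By Lemma \ref{l:coupling}(a), the function $\Lambda=\log(dP/dP')$ equals
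\[
\En_\mu(R)-\En_\nu(Q)+\frac{\|F(x')-F(x)\|_Q^2-\|x'-x\|_R^2}{2\theta}+\psi(x)+\psi(x'),
\]
where $\psi=\varphi_{\mu,R}-\varphi_{\nu,Q}\circ F+\log p$.

By Chebyshev's inequality and the assumed equivalence, $\psi/N\to0$ in $\mu$-measure on $A$. Both marginals of $P$ are dominated by $\mu|_A$. Together with (\ref{e:hyp}), this shows that
\[
\Lambda\le\En_\mu(R)-\En_\nu(Q)+\varepsilon N
\]
outside a set whose $P$-measure tends to zero. On the other hand, $P\{\Lambda<-\varepsilon N\}\le e^{-\varepsilon N}$, since $P'$ has mass at most one. For small $\theta$ some point therefore satisfies both bounds on $\Lambda$, and so $\En_\nu(Q)\le\En_\mu(R)+2\varepsilon N$.
\end{proof}

\section{Gaussian Measures and the Flow of the Euler Equations}\label{s:euler}

We return to $\Hs=\X^1$. A Gaussian measure on $\X^s$ is also one on $\Hs$, and Borel subsets of $\X^s$ are Borel in $\Hs$.

\paragraph{Differences of Solutions.}
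The following lemma is a nonlinear form of the description of the linearized flow modulo compact operators; compare \cite{Vishik1996} and \cite{EbMiPr2006}.

\begin{lemma}\label{l:egorov}
Let $u\in\mathcal O_t$ and $u^k\to u$ in $\X^s$. Suppose that $\varepsilon_k>0$ and that $w^k=(u^k-u)/\varepsilon_k$ tends to zero weakly in $\Hs$. Put $w^k_\tau=(\Phi_\tau(u^k)-\Phi_\tau(u))/\varepsilon_k$. Then for every weight $Q$,
\[
\|w^k_t\|_Q^2-\|w^k\|_{Q^{u,t}}^2\to0 .
\]
\end{lemma}

\begin{proof}
Let $\tau$ range between $0$ and $t$. By Rellich's theorem and the energy estimate, $w^k_\tau\to0$ in $L^2$ uniformly in $\tau$. The two-form $\rho^k_\tau=dw^k_\tau$ satisfies
\[
\partial_\tau\rho^k_\tau+\pounds_{u_\tau}\rho^k_\tau=-\pounds_{w^k_\tau}\Omega^k_\tau ,
\]
where $\Omega^k_\tau$ is the vorticity of $\Phi_\tau(u^k)$. The Lie derivative on the right is the sum of $\nabla_{w^k_\tau}\Omega^k_\tau$ and an expression bilinear in $\Omega^k_\tau$ and $\nabla w^k_\tau$.

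The $\nabla\Omega^k_\tau$ are bounded in $H^{s-2}\subset L^p$ for some $p>n$. If $1/p+1/q=1/2$, the embedding $H^1\subset L^q$ is compact. Hence the right side has $L^2$ norm at most $C\|w^k_\tau\|$, and Gronwall's inequality bounds $w^k_\tau$ in $\Hs$. It follows that $w^k_\tau\to0$ weakly in $\Hs$ for each $\tau$, and in $L^q$ uniformly in $\tau$. So $\nabla_{w^k_\tau}\Omega^k_\tau\to0$ in $L^2$.

Next, $\Omega^k_\tau\to\Omega_\tau$ uniformly. By the Hodge decomposition, $\nabla w^k_\tau$ is obtained from $\rho^k_\tau$ by a fixed classical operator of order zero, up to a harmonic contribution that tends to zero. Thus
\[
\pounds_{w^k_\tau}\Omega^k_\tau=Z_\tau\rho^k_\tau+o(1)\quad\text{in }L^2,
\]
where $Z_\tau\in\mathfrak A$ does not depend on $k$. Since $\pounds_w\Omega=d(i_w\Omega)$, the principal symbol of $Z_\tau$ sends $\xi\wedge b$ to $\xi\wedge i_b\Omega_\tau$ for $b\perp\xi$.

Now pass to Lagrangian variables. With $U_\tau=\eta_\tau(u)^*$ and $\zeta^k_\tau=U_\tau\rho^k_\tau$,
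\[
\frac{d}{d\tau}\zeta^k_\tau=-U_\tau Z_\tau U_\tau^{-1}\zeta^k_\tau+o(1).
\]
By Proposition \ref{p:psido}, the operators $U_\tau Z_\tau U_\tau^{-1}$ form a bounded family in $\mathfrak A$ whose principal symbols are continuous in $\tau$. Replace it by a norm continuous family in $\mathfrak A$ with the same principal symbols. The two families differ by compact operators and $\zeta^k_\tau\to0$ weakly, so by dominated convergence the new error tends to zero in $L^1$ in time with values in $L^2$.

Let $V\in\mathfrak A$ be the time $t$ propagator of the new family. Then $\rho^k_t=U_t^{-1}V\rho^k_0+o(1)$. On forms $\xi_0\wedge\eta_\tau^*b_\tau$, the ODE for the principal symbol of the propagator is exactly (\ref{e:lagr}). Finally,
\[
V^*(U_t^{-1})^*A_QU_t^{-1}V=V^*\,\bigl[(U_t^{-1})^*U_t^{-1}\bigr]\,\bigl[U_tA_QU_t^{-1}\bigr]\,V
\]
lies in $\mathfrak A$, because the first bracket is a continuous bundle endomorphism. The quadratic form of its principal symbol takes the value $|\xi_t|^2\scal{Q(x_t,\xi_t)b_t}{b_t}$ at $\xi_0\wedge b_0$. By (\ref{e:pullback}), its compression to exact forms agrees with that of $A_{Q^{u,t}}$ modulo compact operators. This proves the lemma.
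\end{proof}

\paragraph{The Entropy Identity.}
In the next two propositions we make the following assumption:
\begin{quote}
(NS) \ $\mu$ and $\nu$ are admissible Gaussian measures on $\X^s$, the covariance of $\mu$ has infinite rank, $t\ne0$, and $\mu_t$ is not singular with respect to $\nu$.
\end{quote}
By the Lebesgue decomposition and inner regularity, there is then a compact set $A\subset\mathcal O_t$ with $\mu(A)>0$ such that $(\Phi_t)_*(\mu|_A)$ is equivalent to $\nu|_B$, where $B=\Phi_t(A)$. Replacing $A$ by the support of $\mu|_A$, we may assume that all nonempty relatively open subsets of $A$ and $B$ have positive measure.

Put $N=N_\mu+N_\nu$. By separability and (\ref{e:ess}), there is a sequence $\theta\to0$ along which the limits
\[
\Psi_\mu(Q)=\lim\frac{\En_\mu(\Op Q)-\En_\mu(I)}N,\qquad m_\mu(X)=\lim\frac{\tr(\Gamma_\mu\Op X)}N
\]
exist for all weights $Q$ and symbols $X$. We may assume the same for $\nu$, and also that
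\[
\kappa=\lim N^{-1}\bigl(\En_\mu(I)-\En_\nu(I)\bigr)
\]
exists in $[-\infty,\infty]$.

The functionals $m_\mu,m_\nu$ are linear and positive, with $m_\mu(I)+m_\nu(I)=1$. They are averaged versions of the defect measures of \cite{Tartar1990} and \cite{Gerard1991}. By Proposition \ref{p:sandwich}, $\Psi_\mu$ is concave and locally Lipschitz, and
\begin{equation}\label{e:sandwich}
m_\mu(\log Q)\le\Psi_\mu(Q)\le m_\mu(Q-I).
\end{equation}
The same holds for $\nu$.

\begin{proposition}\label{p:identity}
Assume \textup{(NS)}. Then $\kappa$ is finite, $m_\mu$ and $m_\nu$ are nonzero, and
\begin{equation}\label{e:identity}
\Psi_\nu(Q)=\Psi_\mu(Q^{u,t})+\kappa\qquad\text{for all }u\in A\text{ and all weights }Q .
\end{equation}
\end{proposition}

\begin{proof}
Fix $u\in A$ and $\gamma>0$, and put $R=(1+\gamma)Q^{u,t}$. By Lemma \ref{l:lip}, $Q^{x,t}\le R$ for all $x$ in a compact neighborhood $A'$ of $u$ in $A$. We verify (\ref{e:hyp}) for $\Phi_t$ on $A'$, using the coupling $(x,x_\theta)$ for $\mu$ and $\Op R$.

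By Lemma \ref{l:coupling}, every sequence $\theta\to0$ has a subsequence along which the following hold almost surely on $\{x\in A'\}$: eventually $x_\theta\in A'$, and $\delta/\sqrt{\theta N}$ is bounded in $\Hs$ and tends to zero in $L^2$. In particular it tends to zero weakly in $\Hs$. Since $\theta N\to0$ and $A'$ is compact, also $x_\theta\to x$ in $\X^s$. Lemma \ref{l:egorov} and the inequality $Q^{x,t}\le R$ give
\[
\limsup\frac{\|\Phi_t(x_\theta)-\Phi_t(x)\|_Q^2-\|\delta\|_R^2}{\theta N}\le0
\]
along this subsequence, almost surely on $\{x\in A'\}$. This proves (\ref{e:hyp}).

Theorem \ref{t:compare} now gives $\Psi_\nu(Q)\le\Psi_\mu(R)+\kappa$, and we let $\gamma\to0$. The same argument applies to $\Phi_{-t}$ near $v=\Phi_t(u)$. Since $(Q^{u,t})^{v,-t}=Q$, it gives $\Psi_\mu(Q^{u,t})\le\Psi_\nu(Q)-\kappa$. Hence $\kappa$ is finite and (\ref{e:identity}) holds.

If $m_\mu=0$, then $\Psi_\mu=0$ by (\ref{e:sandwich}), so $\Psi_\nu$ is constant. Then $m_\nu(I)\log2\le\Psi_\nu(2I)=0$, contradicting $m_\mu(I)+m_\nu(I)=1$. The case $m_\nu=0$ is symmetric.
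\end{proof}

\paragraph{Differentiation and Reduction.}
The identity (\ref{e:identity}) is known only at one time, and only on a compact set of initial velocities. Lemma \ref{l:lip} lets us differentiate it in the radial direction, and the scaling law turns that into a derivative in time.

\begin{proposition}\label{p:invariance}
Assume \textup{(NS)}, and let $v\in\supp\mu$ be smooth. Then $\Psi_\mu(e^{\tau\Lg_v}Q)=\Psi_\mu(Q)$ for all smooth weights $Q$ and all $\tau$. Consequently,
\begin{equation}\label{e:ruelle}
m_\mu\bigl(\log(e^{\tau\Lg_v}I)\bigr)\le0 .
\end{equation}
If $n=2$, the measure $m_\mu$ on the projectivized cotangent bundle is invariant under the lifted flow of $v$.
\end{proposition}

\begin{proof}
Identity (\ref{e:identity}) is symmetric under the exchange of $(\mu,A,t,\kappa)$ with $(\nu,B,-t,-\kappa)$. It therefore suffices to derive the first assertion from it with $\nu$ in place of $\mu$.

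Fix a smooth weight $Q$. The function $f(u)=\Psi_\mu(Q^{u,t})$ is locally Lipschitz by Lemma \ref{l:lip}, and it is constant on $A$. For $u\in A$, $v=\Phi_t(u)$ and small $\tau=(a-1)t$, formulas (\ref{e:cocycle}) and (\ref{e:identity}) give
\[
f(au)+\kappa=\Psi_\mu\bigl((Q^{v,\tau})^{u,t}\bigr)+\kappa=\Psi_\nu(Q^{v,\tau})=\Psi_\nu(Q+\tau\Lg_vQ)+o(\tau).
\]
Since $t\ne0$, Lemma \ref{l:level} shows that for $\nu$-almost every $v\in B$
\begin{equation}\label{e:derivative}
\frac d{d\tau}\Big|_{\tau=0}\Psi_\nu(Q+\tau\Lg_vQ)=0
\end{equation}
as a two-sided derivative.

The one-sided directional derivative $D$ of the concave function $\Psi_\nu$ at $Q$ is continuous, positively homogeneous and superadditive. Hence the symbols $X$ with $D(X)=D(-X)=0$ form a closed linear subspace. So the fields satisfying (\ref{e:derivative}) form a closed linear subspace of $\X^s$. It has positive $\nu$-measure and therefore contains $\supp\nu$. This holds for every smooth $Q$. Applying it to $e^{\tau\Lg_v}Q$, we see that $\Psi_\nu(e^{\tau\Lg_v}Q)$ is constant in $\tau$ for smooth $v\in\supp\nu$.

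Inequality (\ref{e:ruelle}) follows from (\ref{e:sandwich}), because $\Psi_\mu(I)=0$. Also by (\ref{e:sandwich}), $\Psi_\mu(I+\varepsilon X)=\varepsilon m_\mu(X)+O(\varepsilon^2)$. When $n=2$, the group $e^{\tau\Lg_v}$ acts by composition with the lifted flow and fixes $I$. Taking $Q=I+\varepsilon X$ with $X$ smooth gives the last assertion.
\end{proof}

\paragraph{The Main Result.}
It remains to see that a fluid stretches wave vectors too much for such an $m_\mu$ to exist. This kind of obstruction is familiar from the work of \cite{Furstenberg1963} on random matrices.

\begin{theorem}\label{t:main}
Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $s>n/2+1$. Let $\mu$ be a Gaussian measure of full support on $\X^s$. Then for every $t\ne0$ the measure $\mu_t$ is singular with respect to every admissible Gaussian measure on $\X^s$, and in particular with respect to $\mu$.
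\end{theorem}

\begin{proof}
Otherwise (NS) holds, and Proposition \ref{p:invariance} applies to every smooth divergence free field. Fix $x_*\in M$. Choose coordinates near $x_*$ in which the volume is Lebesgue measure and the metric is Euclidean at $x_*$. We show that $m=m_\mu$ vanishes over a neighborhood of $x_*$. Since $x_*$ is arbitrary, this contradicts Proposition \ref{p:identity}.

\emph{The case $n=2$.} Let $(\varrho,\phi)$ be polar coordinates about a point $y$ of the chart. Take $v=a(\varrho)\partial_\phi$, smooth and supported in a disc, with $a'\ne0$ on the open punctured disc. The lifted flow sends $(\xi_\varrho,\xi_\phi)$ to $(\xi_\varrho-\tau a'(\varrho)\xi_\phi,\xi_\phi)$. By Poincar\'e recurrence, $\xi_\phi=0$ holds $m$-almost everywhere over the punctured disc; that is, $\xi$ is parallel to $x-y$. Use three noncollinear centers $y$ whose punctured discs contain $x_*$. No $\xi$ satisfies all three conditions, so $m$ vanishes near $x_*$.

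\emph{The case $n\ge3$.} Let
\[
Y_v=\frac{d^2}{d\tau^2}\Big|_{\tau=0}\log(e^{\tau\Lg_v}I).
\]
There is equality in (\ref{e:ruelle}) at $\tau=0$, so $m(Y_v)\le0$. Writing (\ref{e:bas}) in a frame parallel along the trajectory, we see that $Y_v$ is the sum of a quadratic expression $Y(G)$ in $G=\nabla v$ and a term linear in $\nabla_vG$.

Let $e,k\in\mathbb R^n$ be orthonormal, let $\chi$ be a cutoff function near $x_*$, and let $\ell$ be large. The field with components
\[
v^i=-\ell^{-2}\sum_j\partial_j\Bigl(\chi\cos(\ell k\cdot x+\beta)\,(e^ik^j-k^ie^j)\Bigr)
\]
is divergence free and equals $\ell^{-1}\chi\sin(\ell k\cdot x+\beta)\,e+O(\ell^{-2})$. As $e\cdot k=0$,
\[
G=\chi\cos(\ell k\cdot x+\beta)\,e\otimes k+O(\ell^{-1}),\qquad\nabla_vG=O(\ell^{-1}).
\]
Add the inequalities $m(Y_v)\le0$ for $\beta=0$ and $\beta=\pi/2$, and let $\ell\to\infty$. This gives $m(\chi^2Y(e\otimes k))\le0$. Hence $m(\chi^2\overline Y)\le0$, where $\overline Y$ is the average of $Y(e\otimes k)$ over all orthonormal pairs.

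At $x_*$, for a unit vector $\xi$, the endomorphism $\overline Y$ commutes with the orthogonal group of $\xi^\perp$, so it is scalar. For the constant matrix $G=e\otimes k$ we have $\xi_\tau=\xi-\tau(e\cdot\xi)k$. By (\ref{e:det}),
\[
\tr Y(e\otimes k)=(n-2)\frac{d^2}{d\tau^2}\Big|_{\tau=0}\log|\xi_\tau|^2=(n-2)\bigl[2(e\cdot\xi)^2-4(e\cdot\xi)^2(k\cdot\xi)^2\bigr].
\]
Averaging,
\[
\tr\overline Y=(n-2)\Bigl[\frac2n-\frac4{n(n+2)}\Bigr]=\frac{2(n-2)}{n+2}>0 .
\]
Thus $\overline Y$ is positive definite over a neighborhood of $x_*$. For $\chi$ supported there, positivity of $m$ forces $m(\chi^2I)=0$.
\end{proof}

\begin{corollary}\label{c:invariant}
Let $\lambda$ be a probability measure on $\X^s$ with $\lambda_t=\lambda$ for some $t\neq0$. Then $\lambda$ is singular with respect to every Gaussian measure $\mu$ of full support.
\end{corollary}

\begin{proof}
Otherwise $\lambda$ and $\mu$ are equivalent on a set $A$ of positive measure. By Poincar\'e recurrence there is $j\ge1$ such that $A_1=A\cap\Phi_{jt}^{-1}(A)$ has $\lambda(A_1)>0$. The nonzero measure $(\Phi_{jt})_*(\lambda|_{A_1})$ is absolutely continuous with respect to $\mu_{jt}$. It is also dominated by $\lambda|_A$, and so is absolutely continuous with respect to $\mu$. This contradicts Theorem \ref{t:main}.
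\end{proof}

\paragraph{Homogeneous Measures on the Two-Torus.}
Let $M=\mathbb R^2/(2\pi\mathbb Z)^2$. Let $\mathcal K\subset\mathbb Z^2\setminus\{0\}$ contain at most one vector from each pair $\pm k$. Let $\mu$ be the law of the mean zero velocity field with vorticity
\begin{equation}\label{e:series}
\omega=\sum_{k\in\mathcal K}a_k\bigl(g_k\cos k\cdot x+g_k'\sin k\cdot x\bigr),\qquad a_k>0,
\end{equation}
where $g_k,g_k'$ are independent standard Gaussians.

We use the following theorem of \cite{ElHuSv2017}: if a mean zero solution of the Euler equations on this torus has its Fourier support in a fixed finite set at all times, then it is steady, and its Fourier support lies on a line through the origin or on a circle centered at the origin.

\begin{theorem}\label{t:torus}
Suppose that $\sum|k|^{2s-2}a_k^2<\infty$ for some $s>2$. If $\mathcal K$ lies on a line through the origin or on a circle centered at the origin, then almost every sample is steady. In all other cases $\mu_t$ is singular with respect to every admissible Gaussian measure on $\X^s$ for every $t\ne0$, and the measures $\mu_t$, $t\in\mathbb R$, are pairwise singular.
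\end{theorem}

\begin{proof}
Shear flows and eigenfields of the Laplacian are steady, which gives the first statement. Suppose now that $\mathcal K$ lies on no such line or circle, and that for some $t\ne0$ the measure $\mu_t$ is not singular with respect to an admissible $\nu$.

If $\mathcal K$ is infinite, then (NS) holds. For $k\in\mathcal K$, the support of $\mu$ contains the shears $f(k\cdot x)k^\perp$ with $f=\sin$ and $f=\cos$. Their lifted flows send $\xi$ to $\xi-\tau f'(k\cdot x)(k^\perp\cdot\xi)k$. By Proposition \ref{p:invariance} and Poincar\'e recurrence, $k^\perp\cdot\xi=0$ holds $m_\mu$-almost everywhere. Since $\mathcal K$ contains two independent vectors, $m_\mu=0$, a contradiction.

If $\mathcal K$ is finite, let $W=\supp\mu$, and choose $A\subset W$ and $B=\Phi_t(A)$ as before. Let $Y$ be a smooth divergence free field that is $L^2$-orthogonal to $W$. The locally Lipschitz function $v\mapsto\scal{\Phi_{-t}(v)}{Y}_{L^2}$ vanishes on $B$. By (\ref{e:scaling}), its radial derivative at $v=\Phi_t(u)$, $u\in A$, is $t\scal{\nabla_uu}{Y}_{L^2}$. By Lemma \ref{l:level} this quadratic polynomial in $u$ vanishes on a subset of $W$ of positive measure, hence on all of $W$. So the Euler vector field is tangent to $W$, and $W$ is invariant. Applying the theorem just quoted to a field that contains all the modes of $\mathcal K$ gives a contradiction.

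Finally, $\mu_{t-t'}\perp\mu$ implies $\mu_t\perp\mu_{t'}$, since $\Phi_{t'}$ is a homeomorphism.
\end{proof}

\paragraph{Power Laws of Low Regularity.}
The standard measures have all modes present and $a_k=|k|^{-\sigma}$. Theorem \ref{t:torus} covers $\sigma>2$. The vorticity is almost surely bounded exactly when $\sigma>1$, and singularity persists in that whole range.

\begin{theorem}\label{t:rough}
Let $\mu$ be given by \textup{(\ref{e:series})} with all modes present and $a_k=|k|^{-\sigma}$, $\sigma>1$. Then the measures $\mu_t$, $t\in\mathbb R$, are pairwise singular.
\end{theorem}

\begin{proof}
We may assume $\sigma\le2$. Choose $\alpha$ with $(\sigma-1)/\sigma<\alpha<\sigma-1$. Let $\mathcal B$ be the closure in $C^{1,\alpha}$ of the smooth, mean zero, divergence free fields. By Kolmogorov's continuity criterion, $\mu$ is a Gaussian measure on $\mathcal B$. We repeat the proof of Theorem \ref{t:torus} with $\nu=\mu$ and with $\mathcal B$ in place of $\X^s$. Only Proposition \ref{p:EM} and Lemma \ref{l:egorov} need substitutes.

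Solutions with $C^{1,\alpha}$ data are global by Wolibner's theorem. Write $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$. As in \cite{ZhFr2014}, the material velocity $V=\dot\eta$ has mean zero and satisfies
\[
\{V_1,\eta_1\}+\{V_2,\eta_2\}=\curl u,\qquad\{V_1,\eta_2\}-\{V_2,\eta_1\}=0,
\]
where subscripts denote components. The left sides define a linear operator from mean zero $C^{1,\alpha}$ maps $V$ to pairs of mean zero $C^\alpha$ functions, and it depends affinely on $\eta$. When $\eta$ is an area preserving $C^{1,\alpha}$ diffeomorphism, this operator is conjugate to $(\curl,\operatorname{div})$ and is invertible by Schauder theory.

Near the trajectory, therefore, $\eta$ solves a smooth ODE with parameter $u$, and $\eta_t(u)\in C^{1,\alpha}$ is smooth in $(t,u)$. Composition with $C^1$ diffeomorphisms acts continuously on the closure of the smooth functions in $C^\alpha$. Hence $\Phi$ is a continuous flow on $\mathcal B$. This replaces Proposition \ref{p:EM}.

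Lemma \ref{l:egorov} was used only along subsequences of a coupling $(x,x_\theta)$, with both points in a compact set. Let $\eta,\eta'$ be their position maps at time $t$, and let $\omega'=\curl x_\theta$. Then
\[
\curl\bigl(\Phi_t(x_\theta)-\Phi_t(x)\bigr)=(\curl\delta)\circ\eta^{-1}+\bigl[\omega'\circ\eta'^{-1}-\omega'\circ\eta^{-1}\bigr].
\]
By the energy estimate and Gronwall's inequality, the $L^2$ distance between $\eta^{-1}$ and $\eta'^{-1}$ is at most $C\|\delta\|_{L^2}$. So the bracket has $L^2$ norm at most $C\|\delta\|_{L^2}^\alpha$.

Put $J=\theta^{-1/(2\sigma)}$. The eigenvalues of $C_\mu$ in $\Hs$ are comparable to $|k|^{-2\sigma}$, and $c(z)$ is comparable to $\min(1,z)$. Hence $\sqrt{\theta N}$ is comparable to $J^{1-\sigma}$. By Lemma \ref{l:coupling}(b), the covariance of $\delta$ is bounded both by $C\theta$ and by $2C_\mu$, so
\[
\Ex\|\delta\|_{L^2}^2\le C\sum_k|k|^{-2}\min(\theta,|k|^{-2\sigma})\le CJ^{-2\sigma}\log J .
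\]
Since $\alpha\sigma>\sigma-1$, the bracket is $o(\sqrt{\theta N})$ in probability, and so almost surely along a further subsequence. Proposition \ref{p:psido}, applied to the remaining term $(\curl\delta)\circ\eta^{-1}$, gives the conclusion of Lemma \ref{l:egorov} along that subsequence. The rest of the proof is unchanged.
\end{proof}

\section{Conclusions}\label{s:conclusions}

We have shown that Liouville's theorem for truncated fluids has no Gaussian counterpart on classical solutions. A Gaussian ensemble of full support leaves its measure class at once and never enters that of another such ensemble. In particular, no invariant ensemble on $H^s$ can be obtained by multiplying one of these measures by a density.

Three properties of the equations led to the invariance statement of Proposition \ref{p:invariance}:
\begin{enumerate}
\item Weakly small differences of solutions propagate as short waves.
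\item The short wave equations depend in a Lipschitz way on the data when written in Lagrangian variables.
\item Rescaling the velocity amounts to rescaling time.
\end{enumerate}
Other geodesic equations on diffeomorphism groups with a smooth spray, such as the averaged Euler equations, should share these properties. We have not carried out the argument for them.

Two questions about the Euler equations are left open. The first concerns manifolds with boundary, where $m_\mu$ may concentrate on the boundary and a boundary version of Lemma \ref{l:egorov} is needed. The second is the range $0<\sigma\le1$ on the two-torus, which lies between invariant white noise and Theorem \ref{t:rough}. There the vorticity is not a function, and the Lagrangian description used here is not available.

\begin{thebibliography}{99}

\bibitem[Albeverio and Cruzeiro(1990)]{AlCr1990}
Albeverio, S. and A.-B. Cruzeiro [1990], Global flows with invariant (Gibbs) measures for Euler and Navier--Stokes two dimensional fluids, {\em Comm. Math. Phys.} \textbf{129}, 431--444.

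\bibitem[Bedrossian and Latocca(2023)]{BeLa2023}
Bedrossian, J. and M. Latocca [2023], Non-invariance of Gaussian measures under the 2D Euler flow, arXiv preprint.

\bibitem[Bogachev(1998)]{Bogachev1998}
Bogachev, V.~I. [1998], {\em Gaussian Measures}, Amer. Math. Soc.

\bibitem[Coe and Tolomeo(2024)]{CoTo2024}
Coe, J. and L. Tolomeo [2024], Sharp quasi-invariance threshold for the cubic Szeg\H{o} equation, arXiv preprint.

\bibitem[de Suzzoni and Latocca(2026)]{SuLa2026}
de Suzzoni, A.-S. and M. Latocca [2026], Obstruction to quasi-invariance of Gaussian measures under transport flows on Riemannian manifolds, arXiv:2609.01105.

\bibitem[Ebin and Marsden(1970)]{EbMa1970}
Ebin, D.~G. and J.~E. Marsden [1970], Groups of diffeomorphisms and the motion of an incompressible fluid, {\em Ann. of Math.} \textbf{92}, 102--163.

\bibitem[Ebin et~al.(2006)]{EbMiPr2006}
Ebin, D.~G., G. Misio{\l}ek, and S.~C. Preston [2006], Singularities of the exponential map on the volume-preserving diffeomorphism group, {\em Geom. Funct. Anal.} \textbf{16}, 850--868.

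\bibitem[Elgindi et~al.(2017)]{ElHuSv2017}
Elgindi, T., W. Hu, and V. \v{S}ver\'ak [2017], On 2d incompressible Euler equations with partial damping, {\em Comm. Math. Phys.} \textbf{355}, 145--159.

\bibitem[Friedlander and Vishik(1991)]{FrVi1991}
Friedlander, S. and M.~M. Vishik [1991], Instability criteria for the flow of an inviscid incompressible fluid, {\em Phys. Rev. Lett.} \textbf{66}, 2204--2206.

\bibitem[Furstenberg(1963)]{Furstenberg1963}
Furstenberg, H. [1963], Noncommuting random products, {\em Trans. Amer. Math. Soc.} \textbf{108}, 377--428.

\bibitem[G\'erard(1991)]{Gerard1991}
G\'erard, P. [1991], Microlocal defect measures, {\em Comm. Partial Differential Equations} \textbf{16}, 1761--1794.

\bibitem[Janati et~al.(2020)]{JMPC2020}
Janati, H., B. Muzellec, G. Peyr\'e, and M. Cuturi [2020], Entropic optimal transport between unbalanced Gaussian measures has a closed form, {\em Adv. Neural Inf. Process. Syst.} \textbf{33}.

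\bibitem[Kolmogorov(1956)]{Kolmogorov1956}
Kolmogorov, A.~N. [1956], On the Shannon theory of information transmission in the case of continuous signals, {\em IRE Trans. Inform. Theory} \textbf{2}, 102--108.

\bibitem[Lee(1952)]{Lee1952}
Lee, T.~D. [1952], On some statistical properties of hydrodynamical and magneto-hydrodynamical fields, {\em Quart. Appl. Math.} \textbf{10}, 69--74.

\bibitem[Lifschitz and Hameiri(1991)]{LiHa1991}
Lifschitz, A. and E. Hameiri [1991], Local stability conditions in fluid dynamics, {\em Phys. Fluids A} \textbf{3}, 2644--2651.

\bibitem[Liu(2026)]{Liu2026}
Liu, Z. [2026], On the classification of invariant Gaussian measures for the 2D Euler equation, arXiv:2608.01019.

\bibitem[Nikov and Tolomeo(2026)]{NiTo2026}
Nikov, N. and L. Tolomeo [2026], Gaussian measures under the Navier--Stokes and heat flows are mutually singular, arXiv:2610.23591.

\bibitem[Oh et~al.(2018)]{OST2018}
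Oh, T., P. Sosoe, and N. Tzvetkov [2018], An optimal regularity result on the quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation, {\em J. \'Ec. polytech. Math.} \textbf{5}, 793--841.

\bibitem[Ramer(1974)]{Ramer1974}
Ramer, R. [1974], On nonlinear transformations of Gaussian measures, {\em J. Funct. Anal.} \textbf{15}, 166--187.

\bibitem[Seeley(1959)]{Seeley1959}
Seeley, R.~T. [1959], Singular integrals on compact manifolds, {\em Amer. J. Math.} \textbf{81}, 658--690.

\bibitem[Seeley(1965)]{Seeley1965}
Seeley, R.~T. [1965], Integro-differential operators on vector bundles, {\em Trans. Amer. Math. Soc.} \textbf{117}, 167--204.

\bibitem[Tartar(1990)]{Tartar1990}
Tartar, L. [1990], H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations, {\em Proc. Roy. Soc. Edinburgh A} \textbf{115}, 193--230.

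\bibitem[Tzvetkov(2015)]{Tzvetkov2015}
Tzvetkov, N. [2015], Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations, {\em Forum Math. Sigma} \textbf{3}, e28.

\bibitem[Vasylkevych and Marsden(2005)]{VaMa2005}
Vasylkevych, S. and J.~E. Marsden [2005], The Lie-Poisson structure of the Euler equations of an ideal fluid, {\em Dyn. Partial Differ. Equ.} \textbf{2}, 281--300.

\bibitem[Vishik(1996)]{Vishik1996}
Vishik, M.~M. [1996], Spectrum of small oscillations of an ideal fluid and Lyapunov exponents, {\em J. Math. Pures Appl.} \textbf{75}, 531--557.

\bibitem[Wolibner(1933)]{Wolibner1933}
Wolibner, W. [1933], Un th\'eor\`eme sur l'existence du mouvement plan d'un fluide parfait, homog\`ene, incompressible, pendant un temps infiniment long, {\em Math. Z.} \textbf{37}, 698--726.

\bibitem[Zheligovsky and Frisch(2014)]{ZhFr2014}
Zheligovsky, V. and U. Frisch [2014], Time-analyticity of Lagrangian particle trajectories in ideal fluid flow, {\em J. Fluid Mech.} \textbf{749}, 404--430.

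\end{thebibliography}
\end{document}
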